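\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propos}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathsf M}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title[Pair correlation of a flat torus]{Decoupling and the rate of convergence of the pair correlation of a flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula with error $O(T^{-1/210+\eps})$ for the pair correlation of the spectrum of an arbitrary flat $2$-torus. For irrational algebraic tori the pair correlation is Poisson up to $O(T^{-1/53+\eps})$. For tori of Diophantine exponent $A>210$, the exponent in the rate of convergence is exactly $1/A$.

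The proof rests on a sixth moment estimate for Siegel transforms, which we deduce from decoupling for the cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\M$ be a flat two-dimensional torus. After rescaling, the eigenvalues of its Laplacian are the values $B(m)$, $m\in\Z^2$, of a positive definite form
\[
B(x,y)=\mathsf ax^2+2\mathsf bxy+\mathsf cy^2,\qquad \mathsf{ac}-\mathsf b^2=1.
\]
Asymptotically $\pi T$ of them lie below $T$. For $I=[\alpha,\beta]$, the \emph{pair correlation function} is
\begin{equation}\label{eq:R}
R_\M(I,T)=\frac1T\#\{(m,m'): B(m),B(m')\le T,\ 0\ne B(m)-B(m')\in I\}.
\end{equation}
For a Poisson process of the same density the limit would be $\pi^2|I|$. Sarnak~\cite{Sar} obtained this limit for almost every torus, and Eskin, Margulis and Mozes found an explicit sufficient condition.

\begin{thm}[\cite{EMM}, Theorem 1.7]
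Suppose that for some $A$ and all integers $p_1,p_2$ and $n\ge1$,
\begin{equation}\label{eq:dio}
\bigl|\tfrac{\mathsf b}{\mathsf a}-\tfrac{p_1}{n}\bigr|+\bigl|\tfrac{\mathsf c}{\mathsf a}-\tfrac{p_2}{n}\bigr|\gg n^{-A}.
\end{equation}
Then $R_\M(I,T)\to\pi^2|I|$ whenever $0\notin I$.
\end{thm}

Kim and Oh~\cite{KO} recently gave another proof of the underlying theorem on forms of signature $(2,2)$. Inhomogeneous forms are treated by Marklof~\cite{Mar} and, with a rate, by Str\"ombergsson and Vishe~\cite{SV}. For three-dimensional tori see Kim, Marklof and Welsh~\cite{KMW}.

The work closest to ours is that of Lindenstrauss, Mohammadi and Wang~\cite{LMW}. Assuming~\eqref{eq:dio} for a range of $n$ depending on $T$, they proved a formula of the shape~\eqref{eq:main} below. Their exponent depends on $A$ and on the constants in their effective equidistribution theorem~\cite{LMW22}, and is not computed. Here we give numerical exponents, remove the Diophantine hypothesis, and find the optimal exponent when $A$ is large.

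Two kinds of rational objects disturb Poisson statistics. A \emph{rational form} is a positive definite symmetric integer matrix $Q$ with coprime entries. We always write $q=\sqrt{\det Q}$, and define $\rho_Q\ge0$ by letting $e^{\pm\rho_Q}$ be the eigenvalues of $B^{-1}Q/q$. Thus~\eqref{eq:dio} says that $\rho_Q\gg q^{-A}$ for all $Q$. A \emph{primitive pair} $u=(u_1,u_2)$ consists of two primitive vectors of $\Z^2$. Two pairs are \emph{equivalent} if they agree up to order and signs. Writing $B(\cdot,\cdot)$ for the bilinear form of $B$, define the heights
\[
\hgt_T(Q)=q(1+T\rho_Q),\qquad \hgt_T(u)=\|u_1\|\|u_2\|+T|B(u_1,u_2)|.
\]
Among the $(m,m')$ counted in~\eqref{eq:R}, let $M_T(Q)$ be the number with $Q(m)=Q(m')$. Let $M_T(u)$ be the number with $(m+m',m-m')$ in $\Z u_1\times\Z u_2$ or $\Z u_2\times\Z u_1$. For $h\neq0$ put
\[
\mathfrak S_Q(h)=\lim_{n=j!\to\infty}n^{-3}\#\{(m,m')\bmod n: Q(m)-Q(m')\equiv h\}.
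\]
Finally let $\mathsf Z=\mathsf U(\cos\vartheta-\cos\vartheta')$, where $\mathsf U\in[0,1]$ and $\vartheta,\vartheta'\in[0,2\pi]$ are independent uniform random variables.

\begin{thm}\label{thm:main}
Let $\M$ be any flat $2$-torus, let $\eps>0$, let $T$ be large, and let $I\subset[-K,K]$ with $1\le K\le T$. Let $u$ be a primitive pair minimizing $\hgt_T$. Call a rational form $Q$ \emph{resonant} if $q\le T^{1/20}$ and $\hgt_T(Q)\le T^{1/8}$.
\begin{enumerate}
\item If there is no resonant form, then with $\kappa=1/210$,
\begin{equation}\label{eq:main}
R_\M(I,T)=\pi^2|I|+\frac{M_T(u)}T+O(K^2T^{-\kappa+\eps}).
\end{equation}
\item If $Q$ is resonant, then
\[
R_\M(I,T)=\frac{\pi^2}q\sum_{h\ne0}\mathfrak S_Q(h)\,\PP\Bigl(\frac hq+T\rho_Q\mathsf Z\in I\Bigr)+\frac{M_T(Q)}T+O(K^2T^{-\frac1{120}+\eps}).
\]
\item If~\eqref{eq:dio} holds, then~\eqref{eq:main} holds with $\kappa=1/(15A+23)$, whether or not there is a resonant form.
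\end{enumerate}
\end{thm}

In part (2), the eigenvalue differences of a nearby rational torus lie in $\frac1q\Z$, and passing to $\M$ smears each of them by $T\rho_Q\mathsf Z$. The term $M_T(Q)$ comes from the splitting of its multiple eigenvalues. The term $M_T(u)$ is the contribution of almost orthogonal vectors identified in~\cite{EMM,LMW}.

Let $A(\M)\le\infty$ be the infimum of those $A$ for which~\eqref{eq:dio} holds and $|B(u_1,u_2)|\gg(\|u_1\|\|u_2\|)^{1-A}$ for all primitive pairs with $B(u_1,u_2)\ne0$. Put
\[
D_\M(T)=\sup_{I\subset[-1,1]}\bigl|R_\M(I,T)-\pi^2|I|\bigr|.
\]

\begin{coro}\label{cor}
\begin{enumerate}
\item If $\mathsf b/\mathsf a$ and $\mathsf c/\mathsf a$ are algebraic and not both rational, then $R_\M(I,T)=\pi^2|I|+O(K^2T^{-1/53+\eps})$.
\item Under~\eqref{eq:dio}, formula~\eqref{eq:main} also holds with $\kappa=\min(\frac1{210},\frac1{2A})$.
\item If $A(\M)\le210$, then $D_\M(T)\ll T^{-1/210+\eps}$. If $A(\M)>210$, then
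\begin{equation}\label{eq:rate}
\limsup_{T\to\infty}\frac{\log D_\M(T)}{\log T}=-\frac1{A(\M)}.
\end{equation}
In particular, $D_\M$ decays polynomially if and only if $A(\M)<\infty$.
\end{enumerate}
\end{coro}

It is natural to expect~\eqref{eq:rate} for every torus, which for a typical torus would mean square root cancellation. We do not prove this, and the numbers $210$ and $53$ are surely not optimal.

We use neither an equidistribution theorem for unipotent flows nor a Margulis function. The main input is the following estimate, in which $[v,w]=v_1w_2-v_2w_1$.

\begin{thm}\label{thm:six}
Let $W\in C_c^\infty(0,\infty)$ and $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. Let $N\ge2$, and let $\mathcal V$ be a set of vectors in $\R^2$ with lengths in $[N,2N]$ such that $|[v,v']|\ge1$ for distinct $v,v'\in\mathcal V$. Then for all complex numbers $a_v$,
\[
\int\Bigl|\sum_{v\in\mathcal V}a_v\sum_{w\in x\ \mathrm{primitive}}W\Bigl(\frac{\|w\|}N\Bigr)\psi([v,w])\Bigr|^6dx\ll_{\eps,W,\psi} N^\eps\Bigl(\sum_v|a_v|^2\Bigr)^3,
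\]
where the integral is over the space of unimodular lattices in $\R^2$.
\end{thm}

We deduce this in \S\ref{sec:dec} from the cone decoupling theorem of Bourgain and Demeter~\cite{BD}. The scheme of decoupling in small steps and rescaling is familiar from variable coefficient problems, see~\cite{BHS}. Here the rescaling is a measure preserving map of the space of lattices. Decoupling has previously entered effective equidistribution through projection theorems, see~\cite{LMWY}.

As in~\cite{LMW}, we express the count as an average over an expanding circle in a product of two spaces of lattices. In \S\ref{sec:osc} a short closing lemma, in the spirit of~\cite{LMW22}, shows that this circle visits many separated boxes unless $B$ is close to a rational form. The sixth moment then bounds the average. Near a rational form we use Kloosterman sums, as in Estermann's work on the additive divisor problem~\cite{Est}.

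\section{Notation and preliminaries}

We identify forms with symmetric matrices, and write $\|v\|_B=B(v)^{1/2}$, $e(x)=e^{2\pi ix}$ and $\omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Implied constants may depend on $B$ and $\eps$, and on the data in~\eqref{eq:dio} when that is assumed. We let $c_0>0$ be a sufficiently small constant depending on $B$. The notation $X\les Y$ means that $|X|\ll T^\eps Y$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O_j(T^{-j})$ for every $j$.

Fix a Schwartz function $\phi$ such that $\hat\phi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\phi_\tau(s)=\tau\phi(\tau s)$.

The substitution $v=m+m'$, $w=m-m'$ shows that $TR_\M(I,T)$ counts the $v,w\in\Z^2$ with
\begin{equation}\label{eq:vw}
v\equiv w\ (\mathrm{mod}\ 2),\quad B(v)+B(w)+2|B(v,w)|\le4T,\quad B(v,w)\in I\setminus\{0\}.
\end{equation}
If $(v,w)=(d_1u_1,d_2u_2)$ satisfies~\eqref{eq:vw}, then $0<|d_1d_2|\ll KT/\hgt_T(u)$. Hence for every primitive pair,
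\begin{equation}\label{eq:Mu}
M_T(u)\les KT/\hgt_T(u),\quad\text{and}\quad M_T(u)=0\ \text{ if }B(u_1,u_2)=0.
\end{equation}

For $1\ll N_1,N_2\le T$ we always write $S=N_1N_2$. Let $\mathcal P(N_1,N_2)$ be the set of primitive pairs $(v,w)$ with $\|v\|_B/N_1$ and $\|w\|_B/N_2$ in $[\frac12,2]$.

\begin{lemma}\label{lem:upper}
\begin{enumerate}
\item A convex set of area $a$ containing $0$ contains $O(1+a/V)$ primitive vectors of any planar lattice of covolume $V$.
\item At most $O(\min(N_1,N_2)^2+\delta S)$ pairs in $\mathcal P(N_1,N_2)$ have $|B(v,w)|\le\delta$.
\item If $\delta\ge1$, there are $\les\delta S$ pairs of nonzero integer vectors with $\|v\|\le N_1$, $\|w\|\le N_2$ and $|B(v,w)|\le\delta$. The same holds for the form $[Bv,w]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the vectors in (1) by argument. With at most two exceptions, consecutive ones span triangles of area at least $V/2$, and these have disjoint interiors. In (2), assume $N_1\le N_2$. Each of the $O(N_1^2)$ vectors $v$ confines $w$ to a convex set of area $O(\delta N_2/N_1)$, so (1) applies. In (3), write $v=d_1v'$, $w=d_2w'$ with $v',w'$ primitive. By (2), summed dyadically, each $(d_1,d_2)$ contributes $O(\delta S/d_1d_2)$. The same proofs work for $[Bv,w]$.
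\end{proof}

\subsection*{Rational forms}
If $\rho_Q\le1$, then $\|Q\|\asymp q$, and $\rho_Q$ is comparable both to $\|B-Q/q\|$ and to the angle between $B$ and $Q$. For $u=(v,w)$, let $\ell_u\in\Z^3$ be the coefficient vector of the binary form $(v_1x+v_2y)(w_1x+w_2y)$. Regarding a symmetric matrix $Z$ as the vector $(Z_{11},Z_{12},Z_{22})$, we have $Z(v,w)=Z\cdot\ell_u$. Inequivalent primitive pairs give non-proportional vectors $\ell_u$.

\begin{lemma}\label{lem:rat}
\begin{enumerate}
\item If a nonzero integer matrix $Z$ lies within $\delta\le c_0$ of the line $\R B$, it is a multiple of a rational form $Q$ with $q\ll\|Z\|$ and $q\rho_Q\ll\delta$.
\item For $Y\ge1$ we have $\min_Q\hgt_Y(Q)\ll Y^{2/3}$.
\item If $u,u'$ are inequivalent and $\hgt_T(u)\hgt_T(u')\le\sqrt T$, there is a unique rational form $Q$ with $Q\cdot\ell_u=Q\cdot\ell_{u'}=0$, and $\hgt_T(Q)\ll\hgt_T(u)\hgt_T(u')$.
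\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the integer $Z_{12}-Z_{21}$ is $O(\delta)$, so it vanishes. The angle between $Z$ and $\pm B$ is $O(\delta/\|Z\|)$, which gives the claim. Dirichlet's theorem provides $Z$ with $\|Z\|\ll Y^{2/3}$ and $\delta\ll Y^{-1/3}$, whence (2). For (3) apply (1) to $Z=\ell_u\times\ell_{u'}$, noting that $B\times Z=(B\cdot\ell_{u'})\ell_u-(B\cdot\ell_u)\ell_{u'}$.
\end{proof}

The next lemma handles very short intervals. Covering by lines and then using a divisor bound is a standard device in the counting of rational points, cf.~\cite{HB}.

\begin{lemma}\label{lem:thin}
Let $N_1\le N_2$ and $0<\delta\le\min(c_0,N_1/N_2)$. Let $Q$ be a rational form with $\rho_Q\le1$, and put $H=\hgt_{S/\delta}(Q)$. On the pairs in $\mathcal P(N_1,N_2)$ with $|B(v,w)|\le\delta$, we have $|Q(v,w)|\ll\delta H$, and each value of $Q(v,w)$ is taken $\les1+SH^{-1/2}$ times.
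\end{lemma}

\begin{proof}
First, $|Q(v,w)|\ll q\delta+q\rho_QS=\delta H$. Now fix the value of $Q(v,w)$. The differences $\ell$ of the corresponding vectors $\ell_{(v,w)}$ lie in the lattice $Q^\perp\cap\Z^3$, whose covolume is $\asymp q$. They satisfy $\|\ell\|\ll S$ and $|B\cdot\ell|\le2\delta$. The functional $B$ has norm $\asymp\rho_Q$ on $Q^\perp$, so these conditions define a symmetric convex set of area $O(qS^2/H)$. By Minkowski's second theorem, its lattice points lie on $O(1+SH^{-1/2})$ lines. It remains to show that a line carries $\les1$ of our pairs.

Suppose the line contains two of the vectors $\ell_{(v,w)}$, and write its integer points as $\ell+k\ell'$, $k\in\Z$, with $\|\ell\|,\|\ell'\|\ll S$. Then $|B\cdot\ell'|\le2\delta$. Since $B$ is definite, the binary form $\ell'$ has positive discriminant $a$. The discriminant $ak^2+bk+c$ of $\ell+k\ell'$ must be a square $y^2$, so
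\[
(2ak+b)^2-4ay^2=b^2-4ac.
\]
If $b^2\ne4ac$, this has $\les1$ solutions of size $T^{O(1)}$, by the divisor bound in $\mathbb Q(\sqrt a)$. If $b^2=4ac$, all the forms $\ell+k\ell'$ share a linear factor. Then one of $v,w$ is fixed up to $O(1)$ choices, and Lemma~\ref{lem:upper}(1) leaves $O(1+\delta N_2/N_1)=O(1)$ choices for the other.
\end{proof}

\section{Oscillatory sums and values of bilinear forms}

In this section we state the estimate from which Theorem~\ref{thm:main} will be deduced, and prove two counting lemmas. Let $P$ be a fixed positive power of $T$, and assume
\begin{equation}\label{eq:range}
1\le K\le P,\qquad N_1\le N_2\le PN_1,\qquad P^{26}\le S\ll T,\qquad|s_0|\le K.
\end{equation}
We call $\psi$ a \emph{wave} if $\hat\psi$ is supported in $\{1\le|t|\le4\}$ and $\hat\psi^{(j)}\ll_j1$ for all $j$.

\begin{thm}\label{thm:osc}
Assume~\eqref{eq:range}. Let $P^{-3}\le\tau\ll P$, let $\psi$ be a wave, and let $W$ be supported in $[\frac14,4]^2$ with $\partial^jW\ll_jP^{|j|}$. Then, summing over primitive $v,w$ in prescribed classes modulo $2$,
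\[
\sum_{v,w}W\Bigl(\frac{\|v\|_B}{N_1},\frac{\|w\|_B}{N_2}\Bigr)\psi\bigl(\tau(B(v,w)-s_0)\bigr)\les\frac{K^{1/2}}P\Bigl(S+\frac S\tau+|s_0|N_2^2\Bigr),
\]
unless there is a rational form with
\begin{equation}\label{eq:obs}
q\ll P^{10}\quad\text{and}\quad q\rho_Q\ll P^{22}/(\tau S).
\end{equation}
\end{thm}

The proof is given in \S\ref{sec:osc}.

\begin{lemma}\label{lem:window}
Assume~\eqref{eq:range}. Unless~\eqref{eq:obs} holds for some $Q$ with $\tau=1$, we have for small $\eps>0$
\[
\#\{(v,w)\in\mathcal P(N_1,N_2):|B(v,w)-s_0|\le T^\eps/P\}\ll T^{2\eps}K(S+|s_0|N_2^2)/P.
\]
\end{lemma}

\begin{proof}
Fix $\eta\ge1_{[-1,1]}$ with $\hat\eta\in C_c^\infty(\R)$, and let $f(s)=\eta(T^{-\eps}Ps)$. Then $f=f*\phi+\sum_\tau f*(\phi_{2\tau}-\phi_\tau)$, where $\tau$ runs over the powers of $2$ with $1\le\tau\ll P$. The first term is $O(T^\eps P^{-1}(1+|s|)^{-2})$, and Lemma~\ref{lem:upper}(2) bounds its contribution. The others have the form $\psi(\tau s)$ for waves $\psi$. Apply Theorem~\ref{thm:osc} to them, with a fixed smooth $W\ge1_{[1/2,2]^2}$.
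\end{proof}

\subsection*{Integral bilinear forms}
Let $C$ be an integer matrix with $\|C\|\ll q$ and $|\det C|\gg q^2$. Let $\Omega\subset\{(v,w):\|v\|,\|w\|\le N\}$ be defined by $O(1)$ quadratic inequalities, and suppose that its fibres over $v$ are convex. With $\boldsymbol\delta$ the Dirac mass, put
\[
\mathcal J(v)=\int1_\Omega(v,w)\,\boldsymbol\delta(Cv\cdot w-h)\,dw,\qquad V_h(\Omega)=\int\mathcal J(v)\,dv.
\]
Thus $\mathcal J(v)$ is the length of a chord divided by $\|Cv\|$. Let $\Lambda_l=\{v\in\Z^2:l\mid Cv\}$, and let $r_l$ be the Ramanujan sum. By orthogonality of characters,
\[
\sigma_C(h):=\sum_{l\ge1}\frac{r_l(h)}{[\Z^2:\Lambda_l]}=\lim_{n=j!\to\infty}n^{-3}\#\{(v,w)\bmod n:Cv\cdot w\equiv h\}.
\]
For a rational form $C=Q$ the index is $l^2/(l,q^2)$. As $|r_l(h)|\le(l,h)$, it follows that $\sigma_Q(h)\les1$ when $h\neq0$ and $|h|,q\le T^2$.

\begin{lemma}\label{lem:kloos}
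If $0<|h|\le T^2$ and $q^5\le N\le T$, then
\[
\#\{(v,w)\in\Z^4\cap\Omega:Cv\cdot w=h\}-\sigma_C(h)V_h(\Omega)\les q^{2/3}N^{5/3}.
\]
\end{lemma}

\begin{proof}
Let $c\ne0$ and let $g:\Z\to\mathbb C$ be supported in $[-|c|,|c|]$, with $|g|\le1$ and total variation at most $V\ge1$. Then $\sum_a|g(a+k)-g(a)|^2\ll kV$. By Parseval and Cauchy--Schwarz, $\int_{\|\xi\|\asymp1/k}|\hat g|\ll V^{1/2}$, and so $\|\hat g\|_{L^1(\R/\Z)}\ll V^{1/2}\log2|c|$. Weil's bound and completion (see~\cite[Ch.~11, 12]{IK}) therefore give, for $|c|\le T^2$ and uniformly in $\xi\in\R$,
\begin{equation}\label{eq:weil}
\sum_{(a,c)=1}g(a)\,e(\xi a+n\bar a/c)\les\bigl(V(n,c)|c|\bigr)^{1/2}.
\end{equation}

Write $Cv=k(a,c)$ with $a,c$ coprime and $k=k(v)\ge1$. Solutions exist only if $k\mid h$. We treat the $v$ with $|a|\le|c|$, the others being symmetric. The solutions $w$ correspond to the integers $w_1\equiv\bar ah/k\pmod c$ in an interval with endpoints $y_\pm\in[-N,N]$. Their number is $k\mathcal J(v)$ plus the difference of the values of the sawtooth function at $(y_\pm-\bar ah/k)/c$.

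Fix $k$ and $c$. The endpoints $y_\pm$ are semialgebraic functions of $a$ of bounded complexity, so their domain splits into $O(1)$ intervals of monotonicity. Hence $e(jy_\pm/c)$ has variation $O(1+jN/|c|)$. The condition $v\in\Z^2$ restricts $a$ to an arithmetic progression, whose indicator is an average of additive characters. Apply the Erd\H os--Tur\'an inequality with frequencies $j\le J$, use~\eqref{eq:weil}, and sum over $k\mid h$ and $|c|\ll qN$. The sawtooth terms contribute
\[
\les N^2/J+(qN)^{3/2}+J^{1/2}qN^{3/2}.
\]
For $J=N^{1/3}q^{-2/3}$ this is $O(q^{2/3}N^{5/3})$.

Since $k1_{k\mid h}=\sum_{l\mid k}r_l(h)$, the remaining terms add up to $\sum_lr_l(h)\sum_{0\ne v\in\Lambda_l}\mathcal J(v)$. The set $\{\mathcal J>s\}$ is semialgebraic of bounded complexity and lies in a disc about $0$ of radius $r\ll N\min(1,1/qs)$. The nonzero vectors of $\Lambda_l$ have length $\gg l/q$. By Davenport's lemma~\cite{Dav}, the number of them in this set is its area divided by $[\Z^2:\Lambda_l]$, up to $O(\min(rq/l,(rq/l)^2))$. Integrating in $s$ gives
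\[
\sum_{0\ne v\in\Lambda_l}\mathcal J(v)-\frac{V_h(\Omega)}{[\Z^2:\Lambda_l]}\les\min\Bigl(\frac Nl,\frac{qN^2}{l^2}\Bigr).
\]
Weighted by $(l,h)$, these errors sum to $\les N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with parts (1) and (3), which we prove together. Put $P=T^\kappa$. By Lemma~\ref{lem:upper}(3) we may assume $K\le P$. Lemma~\ref{lem:rat}(2) forces $A\ge3/2$ in part (3), so $T\ge P^{45}$ in both cases. In both cases, also, every rational form satisfies
\begin{equation}\label{eq:far}
q\ge P^{10.1}\quad\text{or}\quad Tq\rho_Q\ge P^{26.1}.
\end{equation}

Call a primitive pair \emph{exceptional} if its height $\hgt_T$ is at most $P^4$. By~\eqref{eq:far} and Lemma~\ref{lem:rat}(3), every exceptional pair is equivalent to $u$. If $u$ is not exceptional, $M_T(u)$ is absorbed in the error term by~\eqref{eq:Mu}. So we must count the solutions of~\eqref{eq:vw} whose underlying primitive pair is not exceptional. A prime on a sum indicates this restriction.

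Let $\chi=1_{I\setminus\{0\}}$. By Lemma~\ref{lem:upper}(3), there are $\les KT/P$ solutions with $\min(\|v\|_B,\|w\|_B)\le2\sqrt T/P$. Approximating the quarter disc of radius $2$ from inside and outside, we see that it suffices to prove
\begin{equation}\label{eq:smooth}
\sideset{}{'}\sum_{v\equiv w\,(2)}W\Bigl(\frac{\|v\|_B}{\sqrt T},\frac{\|w\|_B}{\sqrt T}\Bigr)\chi(B(v,w))-\pi|I|T\iint W\les\frac{K^2T}P
\end{equation}
whenever $0\le W\le1$ is supported in $[1/P,3]^2$ and $\partial^jW\ll_jP^{|j|}$. Write $W_v(w)$ for the weight in~\eqref{eq:smooth}, and put $\chi_0=\chi*\phi_{P^{-3}}$.

\subsection*{Low frequencies}
By Poisson summation,
\[
\sum_{w\equiv v\,(2)}W_v(w)\chi_0(B(v,w))=\frac14\sum_{\xi\in\frac12\Z^2}e(\xi\cdot v)\int\hat\chi_0(t)\widehat{W_v}(\xi-tBv)\,dt.
\]
Each integral is at most $\int W_v(w)|\chi_0(B(v,w))|\,dw\ll K\sqrt T/\|v\|\ll KP$ in size. It is negligible unless $\xi$ lies within $T^\eps P/\sqrt T$ of the segment $\{tBv:|t|\le2P^{-3}\}$. In that case $\|\xi\|\ll\sqrt T/P^3$ and $[Bv,\xi]\les P$. By Lemma~\ref{lem:upper}(3) there are $\les T/P^2$ such $(v,\xi)$ with $\xi\ne0$, and they contribute $\les KT/P$.

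For $\xi=0$ only $t\les P^2/T$ matter, and $\hat\chi_0(t)=|I|+O(K^2|t|)$. This term is therefore
\[
\frac{|I|\sqrt T}{2\|v\|_B}\int_0^\infty W\Bigl(\frac{\|v\|_B}{\sqrt T},s\Bigr)ds+O(P^6T^{\eps-1}).
\]
Replacing the sum over $v$ by an integral costs $O(KP^2\sqrt T)$ and gives $\pi|I|T\iint W$. Thus the unrestricted sum with $\chi_0$ in place of $\chi$ satisfies~\eqref{eq:smooth}.

\subsection*{Reduction to primitive vectors}
It remains to bound the difference between the two sums. Write $v=d_1v'$, $w=d_2w'$ with $v',w'$ primitive, put $d=d_1d_2$, and insert smooth dyadic partitions of unity in $\|v'\|_B$ and $\|w'\|_B$. Each resulting piece runs over a set $\mathcal P(N_1,N_2)$, with a weight as in Theorem~\ref{thm:osc} and a condition on $(v',w')$ modulo $2$. By symmetry take $N_1\le N_2$. We have $S\ll T/d$ and $N_2^2\ll T$. Since $\sum1/d\les1$, it is enough to show that
\begin{equation}\label{eq:goal}
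\text{each piece is}\ \les K^2T/(Pd).
\end{equation}

We have $\chi_0(s)\ll KP^{-3}(1+P^{-3}|s|)^{-2}$. By Lemma~\ref{lem:upper}(2), the parts of a piece coming from $\chi$ and from $\chi_0$ are respectively
\begin{equation}\label{eq:triv}
O(N_1^2+KS/d)\quad\text{and}\quad O(KP^{-3}N_1^2+KS/d).
\end{equation}
This proves~\eqref{eq:goal} if $S<T/(Pd)$. It also does so if $N_2>PN_1$, since then $N_1^2<S/P$ and $S\ll T/P$. From now on
\begin{equation}\label{eq:bal}
N_2\le PN_1\quad\text{and}\quad S\ge T/(Pd).
\end{equation}

\subsection*{The range $d\le P^3$}
Here $S\ge T/P^4$, so~\eqref{eq:range} holds and no exceptional pair occurs. Let $f(s)=\chi(ds)$ and $\tau_0=d/P^3$, so that $\chi_0(ds)=f*\phi_{\tau_0}(s)$. Choose $\tau_1=2^j\tau_0\in(P/2,P]$ and write
\[
f-f*\phi_{\tau_0}=(f-f*\phi_{\tau_1})+\sum_{\tau=2^i\tau_0,\ 0\le i<j}f*(\phi_{2\tau}-\phi_\tau).
\]
The first term is bounded, and is negligible at distance more than $T^\eps/P$ from $\{0,\alpha/d,\beta/d\}$. We bound it by Lemma~\ref{lem:window}.

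Since $2\pi it\hat f(t)=e(-t\alpha/d)-e(-t\beta/d)$, each term of the sum equals $\psi(\tau(s-\alpha/d))-\psi(\tau(s-\beta/d))$ for a wave $\psi$. When $K\tau\le1$ we write it instead as $K\tau\psi_1(\tau s)$ for a wave $\psi_1$. We bound these terms by Theorem~\ref{thm:osc}.

In all these applications $|s_0|N_2^2\ll KT/d$ and $\tau S\ge T/P^4$. The latter inequality and~\eqref{eq:far} exclude~\eqref{eq:obs}, and~\eqref{eq:goal} follows.

\subsection*{The range $d>P^3$}
The part coming from $\chi_0$ is acceptable by~\eqref{eq:triv}. Put $\delta=K/d\le P^{-2}$, so that $T/P^2\le S/\delta\ll T$ by~\eqref{eq:bal}. Let $\mathcal N$ be the number of non-exceptional pairs in $\mathcal P(N_1,N_2)$ with $|B(v,w)|\le\delta$. We show that $\mathcal N\les KS/P$.

If $S<P$, any pair counted would have height $O(S+T\delta)=O(P^3)$, so $\mathcal N=0$. Let $S\ge P$ and put $H=\min_Q\hgt_{S/\delta}(Q)$. By~\eqref{eq:far} and Lemma~\ref{lem:rat}(2), $P^8\le H\ll T^{2/3}$. Lemma~\ref{lem:thin}, applied to the minimizing form, gives
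\[
\mathcal N\les(1+\delta H)(1+SH^{-1/2})\ll S/P+S\delta H^{1/2}.
\]
So we may assume $\delta^2H>P^{-2}$. Then $S\ge\delta T/P^2\gg T^{2/3}/P^3\ge P^{27}$. Now Lemma~\ref{lem:window} with $s_0=0$ finishes the proof, unless some rational form has
\begin{equation}\label{eq:bad}
q\ll P^{10}\quad\text{and}\quad q\rho_QS\ll P^{22}.
\end{equation}

In part (3) this cannot happen: $q\ll P^{10}$ implies
\[
q\rho_QS\gg P^{10-10A}\,T^{2/3}P^{-3}=P^{22+1/3}.
\]

In part (1), \eqref{eq:bad} gives $H\ll P^{22}/\delta$. Hence $\delta\gg P^{-24}$ and $S\gg T/P^{26}=P^{184}$. Sort the pairs by $h=Q(v,w)\ll P^{22}$. By Lemma~\ref{lem:thin}, the value $h=0$ occurs $\les1+SH^{-1/2}\ll S/P$ times. For $h\ne0$ apply Lemma~\ref{lem:kloos}, with $N\asymp N_2\le\sqrt{PS}$, to
\[
\Omega=\{\|v\|_B\le2N_1,\ \|w\|_B\le2N_2,\ |B(v,w)|\le\delta\}.
\]
The fibres of $\Omega$ are convex and symmetric, so $V_h(\Omega)$ is a non-increasing function of $|h|$. Thus $\sum_{h\ne0}V_h(\Omega)\le\operatorname{vol}\Omega\ll\delta S$, and
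\[
\mathcal N\les S/P+\delta S+P^{22+20/3}(PS)^{5/6}\ll S/P,
\]
because $S\ge P^{183}$. This proves parts (1) and (3).

\subsection*{The resonant case}
Let $Q$ be resonant and write $\rho=\rho_Q$. The law of $\mathsf Z$ is a mixture of uniform laws on intervals centred at $0$. Also $|\mathsf Z|=2\mathsf U|\sin\frac{\vartheta+\vartheta'}2\sin\frac{\vartheta-\vartheta'}2|$. It follows that
\begin{equation}\label{eq:Z}
\PP(\mathsf Z\in J)\ll|J|^{1-\eps}\quad\text{for every interval }J.
\end{equation}

Sort the solutions of~\eqref{eq:vw} by $h=Q(v,w)=Q(m)-Q(m')$. Those with $h=0$ give $M_T(Q)$. On both sides of the asserted formula only $|h|\ll q(K+T\rho)\le KT^{1/8}$ occur. If $L_1,L_2,L_3$ are the sublattices of index $2$ in $\Z^2$, then
\[
1_{v\equiv w\,(2)}=\sum_{i=1}^31_{L_i}(v)1_{L_i}(w)-1_{2\Z^2}(v)-1_{2\Z^2}(w).
\]
Apply Lemma~\ref{lem:kloos} with $N\asymp\sqrt T$ to each of these five terms and to each component of $I\setminus\{0\}$. The local densities combine according to the same identity. So for $h\ne0$ the number of solutions is $\mathfrak S_Q(h)\mathcal I_h$ up to an error $\les q^{2/3}T^{5/6}$, where $\mathcal I_h$ is the integral of $\boldsymbol\delta(Q(m)-Q(m')-h)$ over the real region in~\eqref{eq:R}. The total error is $\les KT^{1/8+1/30+5/6}=KT^{1-1/120}$.

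To evaluate $\mathcal I_h$, use unimodular coordinates in which $Q/q$ is the identity and $B$ is diagonal. Write $m=\sqrt r(\cos\frac\vartheta2,\sin\frac\vartheta2)$, and similarly for $m'$. Then $B(m)=r(\cosh\rho+\sinh\rho\cos\vartheta)$ and $r-r'=h/q$. The measure becomes $(\pi^2/q)\,dr$ times the uniform probability measure in the angles. With $\eta=KT^{-7/8}$, the variable $r/T$ ranges over $[0,1]$ up to a set of length $O(\eta)$, and
\[
B(m)-B(m')=\frac hq+T\rho\Bigl(\frac rT(\cos\vartheta-\cos\vartheta')+O(\eta)\Bigr).
\]
By~\eqref{eq:Z},
\[
\mathcal I_h=\frac{\pi^2T}q\Bigl(\PP\Bigl(\frac hq+T\rho\mathsf Z\in I\Bigr)+O(T^\eps\eta)\Bigr).
\]
Since $\mathfrak S_Q(h)\le4\sigma_Q(h)\les1$, these errors sum to $\les K^2T^{1/4}$. This proves part (2).\qed

\subsection*{Proof of Corollary~\ref{cor}}
We first estimate the two terms in Theorem~\ref{thm:main}(2). Let $Q$ be resonant, and put
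\[
\varphi(s)=\PP(s+T\rho\mathsf Z\in I),\qquad\Sigma=\frac1q\sum_{h\ne0}\mathfrak S_Q(h)\varphi(h/q).
\]
The function $\varphi$ is unimodal with integral $|I|$, and $\sup\varphi\les K/(1+T\rho)$ by~\eqref{eq:Z}. Let $v$ be Haar random in $\widehat\Z^2$, and let $k=k(v)$ be the largest integer dividing $Qv$. Then $\PP(l\mid k)=(l,q^2)/l^2$. From $Q(v-m')-Q(m')=Q(v)-2Q(v,m')$ we get
\[
\mathfrak S_Q(h)=\mathbb E\bigl[2k\cdot1_{h\equiv Q(v)\ (\mathrm{mod}\ 2k)}\bigr].
\]
So $\Sigma$ is the mean of a Riemann sum for $\varphi$ of mesh $2k/q$, with the point $0$ omitted. This Riemann sum differs from $|I|$ by at most $(4k/q)\sup\varphi$. It vanishes if $k>q(K+2T\rho)$, because the congruence forces $k\mid h$. Hence
\begin{equation}\label{eq:Sigma}
\Sigma-|I|\les K/\hgt_T(Q)\qquad\text{and}\qquad\Sigma\ge|I|-\mathbb E\min(|I|,4k/q).
\end{equation}

A primitive pair $(v,w)$ with $Q(v,w)=0$ has $w=\pm\omega Qv/k$, where $k=k(v)$ divides $q^2$. Fix $k$, and suppose that $\|v\|\|w\|\asymp S$ and $\hgt_T(v,w)\le Y$. Then $v$ lies in a lattice of index $k$, and $\|v\|^2\asymp Sk/q$. In the coordinates used above, $|B(v,w)|\asymp S\rho|\sin2\arg v|$. So $v$ lies in four sectors of angle $O(\min(1,Y/(ST\rho)))$. Apply Lemma~\ref{lem:upper}(1) and sum over $k$ and dyadic $S\ll Y$. For $Y\ll KT$ this gives $\les1+Y/\hgt_T(Q)$ pairs of height at most $Y$. By~\eqref{eq:Mu}, the pairs of height at least $Y_0$ therefore contribute
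\begin{equation}\label{eq:MQ}
\les KT\bigl(Y_0^{-1}+\hgt_T(Q)^{-1}\bigr)
\end{equation}
to $M_T(Q)$. Note also that every primitive pair $u'$ satisfies $|Q\cdot\ell_{u'}|\ll\hgt_T(Q)\hgt_T(u')/T$, so
\begin{equation}\label{eq:conic}
Q\cdot\ell_{u'}=0\quad\text{whenever }\hgt_T(u')\le\sqrt T.
\end{equation}

\emph{Upper bounds.} In (1), Roth's theorem gives~\eqref{eq:dio} for every $A>2$. Schmidt's subspace theorem gives $|B(u_1,u_2)|\gg(\|u_1\|\|u_2\|)^{-3}$ when the left side is nonzero, and then $\hgt_T(u)\gg T^{1/4}$. So (1) follows from Theorem~\ref{thm:main}(3) and~\eqref{eq:Mu}.

In (2) we may assume that there is a resonant $Q$, and~\eqref{eq:dio} gives $\hgt_T(Q)\gg T^{1/A}$. By~\eqref{eq:conic} and Lemma~\ref{lem:rat}(3), every pair inequivalent to $u$ has height $\gg\hgt_T(Q)^{1/2}$. Moreover, either $Q\cdot\ell_u=0$ or $M_T(u)\les K\sqrt T$. Now (2) follows from~\eqref{eq:Sigma} and~\eqref{eq:MQ}.

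If $A>A(\M)$, then all rational forms, and all primitive pairs that are not $B$-orthogonal, have height $\gg T^{1/A}$. Theorem~\ref{thm:main} with~\eqref{eq:Mu}, \eqref{eq:Sigma} and~\eqref{eq:MQ} gives $D_\M(T)\les T^{-1/210}+T^{-1/A}$. These are the upper bounds in (3).

\emph{Lower bound.} If $B$ is proportional to a rational form, its values lie in $\frac1q\Z$ and $D_\M(T)\gg1$. Assume it is not. Let $A_1\le A(\M)$ be the infimum of the exponents in~\eqref{eq:dio}, and take $I=[-1,1]$. For $210<A<A(\M)$ close to $A(\M)$, we find arbitrarily large $T$ with $D_\M(T)\gg T^{-1/A}$.

Suppose first that $A_1<A(\M)$, and take $A>A_1$. There are primitive pairs $u'$ with $S=\|u_1'\|\|u_2'\|$ arbitrarily large and $0<|B(u_1',u_2')|\le S^{1-A}$. Put $T=S^A$. Then $\hgt_T(u')\le2T^{1/A}$, and counting even multiples gives $M_T(u')\gg T^{1-1/A}$. If there is no resonant form, $u'$ is exceptional, hence equivalent to $u$, and~\eqref{eq:main} gives the claim. If $Q$ is resonant, then $M_T(Q)\ge M_T(u')$ by~\eqref{eq:conic}, while $\Sigma-2\les T^{-1/A_1}$ by~\eqref{eq:Sigma}. The claim follows again.

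Suppose now that $A_1=A(\M)$. Choose $Q$ with $q$ large and $\rho_Q\le q^{-A}$, and put $T=q^A/2$. Then $Q$ is resonant. Let $\bar k\ge1$ be the mean of $k(v)$ over primitive $v$. A random $v$ is $d$ times a primitive vector with probability $6/(\pi d)^2$, so~\eqref{eq:Sigma} gives
\[
\pi^2\Sigma\ge2\pi^2-(24+o(1))\,\bar k\,q^{-1}\log q.
\]
For primitive $v\in\Z^2$ with $q^4\le\|v\|_B\le\sqrt T/q^4$, put $w=\omega Qv/k(v)$. Then $\|w\|_B\sim q\|v\|_B/k(v)$. For large $q$ we have $B(v,w)\ne0$, since there is at most one $B$-orthogonal primitive pair up to equivalence. Every $(2d_1v,2d_2w)$ with $d_1>0$, $d_2\ne0$ and both $B$-norms at most $\sqrt T$ is counted by $M_T(Q)$. There are $(1+o(1))Tk(v)/(2q\|v\|_B^2)$ of these. Now $k(v)$ depends only on $v$ modulo $q^2$, and by M\"obius inversion the primitive vectors in our range are equidistributed among the primitive classes. Summing over $v$,
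\[
\frac{M_T(Q)}T\ge\Bigl(\frac6\pi+o(1)\Bigr)\Bigl(\frac A2-8\Bigr)\bar k\,q^{-1}\log q.
\]
Since $\frac6\pi(\frac A2-8)>24$, Theorem~\ref{thm:main}(2) gives $D_\M(T)\gg1/q\gg T^{-1/A}$.\qed

\section{Decoupling on the space of lattices}\label{sec:dec}

We use the decoupling theorem for the cone in $\R^3$ in the following form. It differs from the original by a linear change of variables and a splitting into boundedly many pieces.

\begin{thm}[\cite{BD}, Theorem 1.2]\label{thm:BD}
Let $0<\sigma<1$ and $R>0$, and let $\theta$ run over disjoint subintervals of $[-1,1]$ of length $\asymp\sigma$. Suppose that $\widehat{\Phi_\theta}$ is supported within $O(\sigma^2R)$ of $\{s(1,r,r^2):|s|\asymp R,\ r\in\theta\}$. Then
\[
\Bigl\|\sum_\theta\Phi_\theta\Bigr\|_{L^6(\R^3)}^2\ll_\eps\sigma^{-\eps}\sum_\theta\|\Phi_\theta\|_{L^6(\R^3)}^2.
\]
\end{thm}

Let $G=\SL_2(\R)$, let $\Gamma$ be the principal congruence subgroup of level $2$, and give $X=G/\Gamma$ its invariant probability measure. Fix a nonzero class in $(\Z/2)^2$. For $x=g\Gamma$, let $x^*$ be the image under $g$ of the primitive vectors in this class. Put $\tilde f(x)=\sum_{w\in x^*}f(w)$.

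\begin{propos}\label{prop:six}
Let $1\le n,L,R\le T^{O(1)}$. Let $\mathcal V$ be a set of $T^{O(1)}$ vectors of length $\asymp R/n$, at most $M$ of which have direction in any given arc of length $L/R$. For $v\in\mathcal V$ let
\[
f_v(w)=\int\mathcal A_v(w,t)\,e(t[v,w])\,dt,
\]
where $\mathcal A_v$ is supported in $\{\|w\|\asymp n,\ |t|\asymp1\}$ and $\partial_w^i\partial_t^j\mathcal A_v\ll_{i,j}(L/n)^{|i|}L^j$. Then
\[
\Bigl\|\sum_v\tilde f_v\Bigr\|_{L^6(X)}^2\les M\sum_v\|\tilde f_v\|_{L^6(X)}^2+T^{-100}.
\]
\end{propos}

\begin{proof}
Put $\sigma=T^{-\eps}$. For an arc $\Theta$ of directions, let $F_\Theta$ be the sum of $\tilde f_v$ over the $v$ with direction in $\Theta$. Suppose that $\Theta$ has length $\delta$, where $L\sigma^{-5}/R\le\delta\le1$, and divide it into arcs $\theta$ of length $\asymp\sigma\delta$. We claim that, up to a negligible error,
\begin{equation}\label{eq:step}
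\|F_\Theta\|_6^2\ll\sigma^{-\eps}\sum_\theta\|F_\theta\|_6^2.
\end{equation}
Starting from $O(1)$ arcs and applying~\eqref{eq:step} $O(1/\eps)$ times, we reach arcs of length less than $L\sigma^{-5}/R$, at a total cost of $T^{O(\eps)}$. Each of these contains $O(\sigma^{-5}M)$ of the vectors, so Cauchy--Schwarz gives the proposition.

To prove~\eqref{eq:step}, rotate so that $\Theta$ is centred at the vertical, and let $g=\operatorname{diag}(\delta^{-1/2},\delta^{1/2})$. Replace $v$ by $gv$ and $f_v$ by $f_v\circ g^{-1}$. This changes none of the norms, because $g$ preserves the measure on $X$. Since $g$ also preserves $[\cdot,\cdot]$, the new $f_v$ has amplitude $\mathcal A_v(g^{-1}w,t)$. Now $v=v_2(r_v,1)$ with $|v_2|\asymp\delta^{1/2}R/n$, and the arcs $\theta$ become intervals of length $\asymp\sigma$ for $r_v\in[-1,1]$.

Identify $y\in\R^3$ with $Y=\left(\begin{smallmatrix}y_2/2&y_1\\-y_3&-y_2/2\end{smallmatrix}\right)$, so that
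\begin{equation}\label{eq:cone}
[(r,1),Y(r,1)]=-(y_1+y_2r+y_3r^2).
\end{equation}
For small $y$ put $\nu(y)=\det(1+Y)^{1/2}$ and $b(y)=(1+Y)/\nu(y)\in G$. Fix a nonzero $\eta\in C_c^\infty(\R^3)$. Given $x\in X$, we have
\[
\eta(y/\sigma^2)F_\theta(b(y)x)=\sum_{r_v\in\theta}\sum_{w\in x^*}\Phi_{v,w}(y),\qquad\Phi_{v,w}(y)=\eta(y/\sigma^2)f_v(b(y)w).
\]
By Lemma~\ref{lem:upper}(1) there are $T^{O(1)}$ nonzero terms, uniformly in $x$.

Integration by parts in $t$ shows that $\Phi_{v,w}$ is negligible unless, for some $y=O(\sigma^2)$, the vector $w'=b(y)w$ satisfies $|[v,w']|\le L/\sigma$ and $\|g^{-1}w'\|\asymp n$. In that case write $w'=\lambda(r_v,1)+(\mu,0)$. The first condition gives $|\mu|\ll\sigma^4\delta^{1/2}n$, and then the second gives $|\lambda|\asymp\delta^{1/2}n$. Consequently
\begin{equation}\label{eq:par}
w=\lambda\bigl((r_v,1)+O(\sigma^2)\bigr),\qquad|\lambda v_2|\asymp\delta R.
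\end{equation}
For such a term, a change of variable in $t$ gives
\[
\Phi_{v,w}(y)=\int\eta(y/\sigma^2)\,\nu(y)\,\mathcal A_v\bigl(g^{-1}b(y)w,\nu(y)t\bigr)\,e\bigl(t[v,w]+t[v,Yw]\bigr)\,dt.
\]
The phase is affine in $y$. By~\eqref{eq:cone} and~\eqref{eq:par}, its frequency is
\[
-t\lambda v_2\bigl((1,r_v,r_v^2)+O(\sigma^2)\bigr).
\]
Since $\|g^{-1}\|\|w\|\ll n$, each $y$-derivative of the amplitude costs $O(L\sigma^{-2})$. Up to an error negligible in $L^6(\R^3)$, we may therefore restrict the Fourier transform of the amplitude to the ball of radius $L\sigma^{-3}\le\sigma^2\delta R$.

Theorem~\ref{thm:BD} now applies at scale $\delta R$. Up to a negligible error, uniformly in $x$,
\[
\|\eta(y/\sigma^2)F_\Theta(b(y)x)\|_{L^6(dy)}^2\ll\sigma^{-\eps}\sum_\theta\|\eta(y/\sigma^2)F_\theta(b(y)x)\|_{L^6(dy)}^2.
\]
Take $L^3(X)$ norms and use the triangle inequality. As each $b(y)$ preserves the measure on $X$, we obtain~\eqref{eq:step}.
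\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Normalize so that $\max|a_v|=1$. Apply Proposition~\ref{prop:six} to each of the three classes modulo $2$, with $T=n=N$, $R=N^2$, $L=1$ and $f_v(w)=a_vW(\|w\|/N)\psi([v,w])$. Then $M\ll1$, and $\|\tilde f_v\|_\infty\ll|a_v|$ by Lemma~\ref{lem:upper}(1).
\end{proof}

\section{Proof of Theorem~\ref{thm:osc}}\label{sec:osc}

Put $g_1=B^{1/2}$ and $g_2=\omega B^{1/2}$. Then $[g_1v,g_2w]=B(v,w)$ and $\|g_iv\|=\|v\|_B$. The matrix $J=g_1^{-1}g_2=\omega B$ satisfies $J^2=-1$. We start with the closing lemma.

\begin{lemma}\label{lem:closing}
Let $U\ge2$, let $\delta$ be sufficiently small, and let $\mathcal S\subset\SL_2(\Z)^2$. Suppose that every $(\sigma_1,\sigma_2)\in\mathcal S\mathcal S^{-1}$ satisfies $\|\sigma_i\|\le U$ and $\|\sigma_1-J\sigma_2J^{-1}\|\le\delta$. Then either $\#\mathcal S\ll\log U$, or there is a rational form with $q\ll U$ and $q\rho_Q\ll\delta$.
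\end{lemma}

\begin{proof}
For $\sigma\in G$, the identity $J\sigma+(J\sigma)^{-1}=\operatorname{tr}(J\sigma)$ gives $J\sigma J^{-1}=\sigma^{-1}-\operatorname{tr}(J\sigma)J$. So for $(\sigma_1,\sigma_2)\in\mathcal S\mathcal S^{-1}$,
\[
\omega^{-1}(\sigma_1-\sigma_2^{-1})=-\operatorname{tr}(J\sigma_2)B+O(\delta).
\]
If the left side is ever nonzero, Lemma~\ref{lem:rat}(1) provides the rational form.

Otherwise all elements of $\mathcal S\mathcal S^{-1}$ have the form $(\sigma^{-1},\sigma)$ with $\operatorname{tr}(J\sigma)\ll\delta$. Translating on the right, assume $(1,1)\in\mathcal S$. If $(\sigma^{-1},\sigma)$ and $(\sigma'^{-1},\sigma')$ belong to $\mathcal S$, their quotient has the same form, which says that $\sigma$ and $\sigma'$ commute. Suppose $\sigma\ne\pm1$, and write its traceless part as $\omega Z$. Then $Z$ is symmetric, half-integral and nonzero, and $\operatorname{tr}(B^{-1}Z)=-\operatorname{tr}(J\sigma)\ll\delta$. Thus $Z$ is indefinite, that is, $\sigma$ is hyperbolic. Its centralizer in $\SL_2(\Z)$ is cyclic up to sign, with a hyperbolic generator, and so has $O(\log U)$ elements of norm at most $U$.
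\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:osc}]
Assume that no rational form satisfies~\eqref{eq:obs}. Put
\[
a=\operatorname{diag}(P^{11/2},P^{-11/2}),\qquad n_i=P^{-11/2}N_i,\qquad R=n_1n_2=P^{-11}S.
\]
Then $n_1\ge1$ and $\tau R\ge P^{12}$. Also put $\Lambda=N_2/N_1\le P$ and $\Xi=1+\tau^{-1}+|s_0|\Lambda$. We must show that the sum in the theorem is $\les K^{1/2}\Xi S/P$.

Call $\mathcal A(v,w,t)$ \emph{admissible} if it is supported in $\{\|v\|\asymp n_1,\ \|w\|\asymp n_2,\ |t|\asymp1\}$ and $\partial_v^i\partial_w^j\partial_t^k\mathcal A\ll_{i,j,k}(P/n_1)^{|i|}(P/n_2)^{|j|}$. Using the two prescribed classes modulo $2$, define on $X\times X$
\[
E_{\mathcal A}(x_1,x_2)=\sum_{v\in x_1^*}\sum_{w\in x_2^*}\int\mathcal A(v,w,t)\,e\bigl(t\tau([v,w]-s_0)\bigr)\,dt.
\]

\emph{Passage to a circle.} Fix a nonzero smooth $\eta_1\ge0$ supported in $[-1,1]$, and $\eta_2\in C_c^\infty(\R)$ equal to $1$ on $[-2,2]$. The amplitude
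\[
\eta_1\Bigl(\frac{v_1}{v_2}\Bigr)\eta_2\Bigl(\frac{w_1}{w_2}\Bigr)W\Bigl(\frac{\|a^{-1}v\|}{N_1},\frac{\|a^{-1}w\|}{N_2}\Bigr)\hat\psi(t)
\]
is admissible. Let $E$ be the corresponding function, and put $z_\theta=(ar_\theta g_1\Gamma,ar_\theta g_2\Gamma)$, where $r_\theta$ is the rotation by $\theta$.

The integral $\int_0^{2\pi}E(z_\theta)\,d\theta$ is the sum in the theorem, with each term multiplied by the integral over $\theta$ of the two cutoffs. Terms with $|B(v,w)|>K+T^\eps/\tau$ are negligible. For the others, the lines through $g_1v$ and $g_2w$ make an angle $\les P^{-23}$, so the second cutoff equals $1$ wherever the first is nonzero. The integral of the first cutoff does not depend on $v$ and is $\asymp P^{-11}$. By H\"older's inequality, it therefore suffices to prove
\begin{equation}\label{eq:circle}
\int_0^{2\pi}|E(z_\theta)|^6d\theta\les K^3\Xi^6R^6P^{-6}.
\end{equation}

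\emph{The sixth moment.} Let $\mathcal A$ be admissible and fix $x_1$. Apply Proposition~\ref{prop:six} to the vectors $\tau v$, where $v\in x_1^*$ and $\|v\|\asymp n_1$. Take the amplitudes $\mathcal A(v,w,t)e(-t\tau s_0)$, with $n=n_2$, $L=KP$, and $\tau R$ in place of $R$. By Lemma~\ref{lem:upper}(1), uniformly in $x_1$,
\[
\#\mathcal V\ll\frac R\Lambda,\qquad M\ll1+\frac L{\tau\Lambda},\qquad\|\tilde f_v\|_\infty\ll1+|s_0|\Lambda+\frac\Lambda\tau.
\]
Since $\tau,\Lambda\ll L$, we obtain
\begin{equation}\label{eq:L6}
\|E_{\mathcal A}\|_{L^6(X\times X)}^2\les\frac R\tau\Bigl(\frac\tau\Lambda+\frac L{\Lambda^2}\Bigr)\Bigl(1+|s_0|\Lambda+\frac\Lambda\tau\Bigr)^2\ll\frac{KPR\,\Xi^2}\tau.
\end{equation}

\emph{Thickening the circle.} Consider the box
\[
\mathsf B=\{(b,b'b)\in G\times G:\|b-1\|\le P^{-1},\ \|b'-1\|\le(\tau R)^{-1}\},
\]
of Haar measure $|\mathsf B|\asymp(P\tau R)^{-3}$. Let $Y\in\mathfrak{sl}_2(\R)$ be bounded. Differentiating $E_{\mathcal A}$ along $P^{-1}(Y,Y)$ acts only on the amplitude, since $[v,w]$ is invariant. Differentiating along $(\tau R)^{-1}(0,Y)$ produces in addition the amplitude $2\pi itR^{-1}[v,Yw]\mathcal A$. Both operations preserve admissibility. The Sobolev inequality with two derivatives, on $\mathsf B$ rescaled to unit size, thus gives
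\[
|E(z)|^6\ll|\mathsf B|^{-1}\sum_{\mathcal A}\int_{\mathsf B}|E_{\mathcal A}(gz)|^6dg,
\]
where the sum is over $O(1)$ admissible amplitudes that do not depend on $z$. Integrating along the circle and unfolding,
\begin{equation}\label{eq:unfold}
\int_0^{2\pi}|E(z_\theta)|^6d\theta\ll(P\tau R)^3\sup_{g\in G\times G}\mu(g)\sum_{\mathcal A}\|E_{\mathcal A}\|_6^6,
\end{equation}
where
\[
\mu(g)=\sum_{\gamma_1,\gamma_2\in\Gamma}\bigl|\{\theta:g\in\mathsf B\cdot(ar_\theta g_1\gamma_1,ar_\theta g_2\gamma_2)\}\bigr|.
\]

\emph{Returns to a box.} If $\theta,\theta'$ belong to the same term of $\mu(g)$, then $ar_{\theta-\theta'}a^{-1}=1+O(P^{-1})$. So each term is $O(P^{-12})$. Let $\mathcal S$ be the set of $(\gamma_1,\gamma_2)$ whose term is nonzero. For $(\sigma_1,\sigma_2)\in\mathcal S\mathcal S^{-1}$ there are $\theta,\theta'$ such that
\[
g_i\sigma_ig_i^{-1}=r_\theta^{-1}a^{-1}b_i\,a\,r_{\theta'},\qquad b_1=1+O(P^{-1}),\quad b_2=b_1+O((\tau R)^{-1}).
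\]
Hence $\|\sigma_i\|\ll P^{10}$ and
\[
\|\sigma_1-J\sigma_2J^{-1}\|\ll\frac{P^{11}}{\tau R}=\frac{P^{22}}{\tau S}\le P^{-1}.
\]
Since~\eqref{eq:obs} fails, Lemma~\ref{lem:closing} gives $\#\mathcal S\ll\log P$. Thus $\mu(g)\les P^{-12}$. Inserting this and~\eqref{eq:L6} into~\eqref{eq:unfold} gives~\eqref{eq:circle}.
\end{proof}

\end{document}
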